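\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{la}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\tK}{\tilde K}
\newcommand{\tR}{\tilde R}
\newcommand{\tU}{\tilde U}

\begin{document}
\title{Universal covers of affine curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when two smooth affine curves over an algebraically closed field of characteristic $p$ have a common finite \'etale cover, or equivalently have isomorphic universal covers. Over $\Fp$ they always do, by a theorem of Tamagawa. In general there is a dichotomy. A curve whose canonical class is torsion has the universal cover of the affine line. For any other curve, the fundamental group has finite index in the automorphism group of the universal cover, and the curves sharing that universal cover are the \'etale covers of a unique minimal orbifold. This is a counterpart to the theorems of Margulis and Mochizuki on arithmetic and non-arithmetic curves.
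\end{abstract}

\maketitle

\section{Introduction.}

The subject of this paper is the uniformization problem for affine curves in characteristic $p$: which universal covers occur, and which curves have the same one?

Call two curves over an algebraically closed field $k$ \emph{commensurable} if some curve is a finite \'etale cover of both. For hyperbolic curves over $\mathbb C$ this relation is well understood. By Margulis \cite{Ma}, a Fuchsian lattice has finite index in its commensurator unless it is arithmetic. So a non-arithmetic commensurability class consists of the \'etale covers of a single orbifold, the hyperbolic core of Mochizuki \cite{Mo}. In characteristic $p$, wild ramification at infinity gives an affine curve far more \'etale covers, and Tamagawa \cite{Ta06} showed that any two affine curves over $\Fp$ are commensurable. This leaves the problem of classifying affine curves up to commensurability over the other algebraically closed fields of characteristic $p$.

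Our main result (Theorem~\ref{main}) solves this problem over every such field. Let $U$ be an affine curve of genus $g$ with $r$ points at infinity, and let $\tU$ be its universal cover. If the canonical bundle $\Omega_U$ has finite order in $\Pic(U)$, then $U$ is commensurable with the affine line. If it has infinite order, then
\[
[\Aut_k(\tU):\pi_1(U)] \le 2g-2+r,
\]
and the curves commensurable with $U$ are exactly the \'etale covers of one minimal orbifold, which may have wild orbifold points. Every minimal affine orbifold whose canonical class has infinite order arises from exactly one commensurability class.

The two cases are as far apart as possible. In the first, $\Aut_k(\tU)$ is transitive on the points of $\tU$. In the second, $\tU$ often has no automorphisms besides deck transformations, and then it determines $U$. This happens whenever the Jacobian is simple (Corollary~\ref{simple}). It follows that the number of commensurability classes is the cardinality of $k$ as soon as $k\neq\Fp$.

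The result can also be stated in terms of correspondences. A pair of finite \'etale maps $U\leftarrow V\to U'$ is said to \emph{have a core} if $k(U)\cap k(U')\neq k$ inside $k(V)$. In characteristic zero, the hyperbolic curves that take part in an \'etale correspondence without a core are the arithmetic ones \cite{Mo}. Krishnamoorthy \cite{Kr} investigated what should replace this statement in characteristic $p$. Corollary~\ref{equiv} gives the answer for affine curves: they are the curves with torsion canonical bundle. We do not treat projective curves.

The torsion case of the theorem contains Tamagawa's result, since $\Pic(U)$ is a torsion group when $k=\Fp$. Our proof of that case is short, and uses the familiar device of adding high $p$-th powers to an equation; compare \cite{Ab}, \cite{Ke} and especially \cite{Ta03}. The principal new point is the rigidity in the remaining case. The closest result that we know is in \cite{Kr}, where Jacobians are used to control the invariant line bundles of a correspondence of projective curves without a core. For affine curves the canonical class is invariant only modulo the points at infinity, whose number grows without bound in \'etale covers. We overcome this by using the positivity of the Rosati involution. For the related question of when an \'etale cover of one curve dominates another, see \cite{BT}, \cite{Bu} and Corollary~\ref{dominate} below.

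The paper is organized in the following way. Section~\ref{flex} treats curves with torsion canonical bundle. Section~\ref{common} shows that a correspondence preserving a line bundle of infinite order has a core. Section~\ref{orb} identifies quotients of the universal cover with orbifolds. Section~\ref{final} deduces the main theorem and its corollaries, and ends with a comparison to characteristic zero.

\medskip

{\it Terminology and Notation:}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$. \emph{Curves} are smooth and connected over $k$, and morphisms are $k$-morphisms. A \emph{cover} is a finite, generically separable morphism of curves. The \emph{genus} and the \emph{points at infinity} of an affine curve refer to its smooth completion. We write $\Pic(U)_\Q=\Pic(U)\otimes\Q$, and $\kappa(U)\in\Pic(U)_\Q$ for the class of $\Omega_U$. If $\pi:V\to U$ is a cover of degree $d$, then $\pi_*\pi^*=d$, so $\pi^*$ is injective on $\Pic(U)_\Q$. If $\pi$ is \'etale, then $\kappa(V)=\pi^*\kappa(U)$. Thus the vanishing of $\kappa$ depends only on the commensurability class.

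Let $U=\Spec R$ be an affine curve with function field $K$. We write $\tK$ for the maximal separable algebraic extension of $K$ that is unramified over $U$, and $\tR$ for the integral closure of $R$ in $\tK$. The \emph{universal cover} is $\tU=\Spec\tR$, and we put
\[
\Pi_U=\Gal(\tK/K)\ \subset\ \Gamma_U=\Aut_k(\tR).
\]
Commensurable curves have isomorphic universal covers. Conversely, suppose that $\tR=\tR'$ for a second affine curve $\Spec R'$. By finite generation there are subrings $R'\subset R_1\subset R_1'$ of $\tR$, with $R_1$ finite \'etale over $R$ and $R_1'$ finite \'etale over $R'$. The intermediate cover $\Spec R_1\to\Spec R'$ is then \'etale as well, so the curves are commensurable.

\section{Producing exact differentials without zeros.}\label{flex}

In this section we show that an affine curve with torsion canonical bundle is commensurable with $\A^1$. The task is to find, on some \'etale cover, a function whose differential vanishes nowhere. A torsion line bundle of $p$-power order becomes trivial on a purely inseparable cover. The following lemma lets us replace that cover by an \'etale one while keeping a given function invertible.

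Let $U=\Spec R$ be an affine curve, let $t_1,\dots,t_m$ generate $R$ as a $k$-algebra, and let $q$ be a power of $p$. Put $B=R[y_1,\dots,y_m]$, and consider the homomorphism of $R$-algebras
\[
\varepsilon:B\to R^{1/q},\qquad y_i\mapsto t_i^{1/q}.
\]
It is surjective because $k$ is perfect.

\begin{la}\label{approx}
Let $H\in B$ be such that $\varepsilon(H)$ is a unit. Then $\Spec B$ contains a closed curve $V$ that is a finite \'etale cover of $U$ and on which $H$ is invertible.
\end{la}

\begin{proof}
Put $g_i=y_i^q-t_i$. Over each $u\in U(k)$ the $g_i$ have exactly one common zero in $\Spec B$. Since $\varepsilon(g_i)=0$, this zero is the image of the point of $\Spec R^{1/q}$ over $u$. Hence $H$ does not vanish at any common zero of the $g_i$.

Choose a power $Q\geq p$ of $p$ with $qQ>1+p\deg H$, where $\deg$ is the total degree in the $y_i$. Set
\[
\Phi_i=g_i^Q+H^p y_i,\qquad C=B/(\Phi_1,\dots,\Phi_m).
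\]
Each $\Phi_i$ is the sum of $y_i^{qQ}$ and terms of smaller total degree. So $C$ is a free $R$-module of rank $(qQ)^m$. If $H$ vanished at a $k$-point of $\Spec C$, then all the $g_i$ would vanish there, which we have excluded. Thus $H$ is a unit of $C$. The Jacobian matrix $(\partial\Phi_i/\partial y_j)$ is $H^p$ times the identity, so $C$ is \'etale over $R$. Any connected component $V$ of $\Spec C$ has the required properties.
\end{proof}

\begin{prop}\label{torsion}
Let $U$ be an affine curve with $\kappa(U)=0$. Then there are finite \'etale covers $V\to U$ and $x:V\to\A^1$ with the same source. They can be chosen so that $\cO(U)\cap k[x]=k$ inside $\cO(V)$.
\end{prop}

\begin{proof}
Write the order of $\Omega_U$ as $nN$, where $N$ is a power of $p$ (possibly $1$) and $n$ is prime to $p$. The line bundle $\Omega_U^{\otimes N}$ becomes trivial on a $\mu_n$-torsor over $U$. Let $U_1=\Spec R$ be a connected component of this torsor. It is \'etale over $U$, so $\Omega_R^{\otimes N}\cong R$. Fix such an isomorphism, and use the notation above with $q=pN$.

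The $N$-th power map identifies $R^{1/N}$ with $R$ as a ring, and identifies $R^{1/N}\otimes_R\Omega_R$ with $\Omega_R^{\otimes N}$. So $R^{1/N}\otimes_R\Omega_R$ has a generator $\sum_j a_j\otimes dt_j$, with $a_j\in R^{1/N}$. Choose $G_j\in B$ with $\varepsilon(G_j)=a_j^{1/p}$, and put
\[
\theta=\sum_j G_j^p\otimes dt_j\in B\otimes_R\Omega_R,
\qquad
H=\theta^{\otimes N}\in B\otimes_R\Omega_R^{\otimes N}\cong B.
\]
Then $\varepsilon(H)$ is a unit. Lemma~\ref{approx} provides a finite \'etale cover $V_1\to U_1$, contained in $\Spec B$, on which $H$ is invertible. So $\theta$ restricts to a nowhere vanishing differential on $V_1$. This differential is $df$, where $f$ is the restriction to $V_1$ of $\sum_jG_j^pt_j$.

By \cite[Lemma~1]{HS}, given a point of a projective curve, there is a cover that is branched only at that point and has at least two points above it. Apply this to a point at infinity of $V_1$. We obtain a finite \'etale cover $V\to V_1$ and distinct points at infinity $v_1,v_2$ of $V$ that lie over the same point at infinity $\sigma$ of $U$. Let $m_i$ be the ramification index of $v_i$ over $\sigma$. By Riemann--Roch there is a $z\in\cO(V)$ that has a pole at every point at infinity, and whose pole orders $n_i$ at the $v_i$ satisfy $n_1/m_1\ne n_2/m_2$.

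Put $x=f+z^Q$, with $Q$ a large power of $p$. Then $dx=df$ has no zero on $V$, and at each point at infinity the pole order of $x$ is $Q$ times that of $z$. Hence $x:V\to\A^1$ is finite and \'etale. Finally, suppose that a polynomial in $x$ of degree $d>0$ lies in $\cO(U)$. Its pole order at $\sigma$ is then $dQn_i/m_i$ for both $i=1$ and $i=2$, contrary to the choice of $z$.
\end{proof}

\section{Finding common quotients.}\label{common}

We now turn to the obstruction. The next proposition will be applied to the canonical class, but it holds for any line bundle and does not require the covers to be \'etale. The idea is that the two covers define orthogonal projectors on the Jacobian of the source. If they fix a common class, even modulo the points at infinity, then their images share an abelian subvariety.

\begin{prop}\label{core}
Let $\pi_i:V\to W_i$, for $i=1,2$, be covers of affine curves. Suppose that
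\[
\pi_1^*\Pic(W_1)_\Q\ \cap\ \pi_2^*\Pic(W_2)_\Q\ \neq\ 0
\]
in $\Pic(V)_\Q$. Then $k(W_1)\cap k(W_2)\neq k$ inside $k(V)$.
\end{prop}

\begin{proof}
Let $\lambda$ be a non-zero element of the intersection. Extend $\pi_i$ to a cover $Y\to Z_i$ of the smooth completions, and let $d_i$ be its degree. Put $S=Y-V$, and let $J$ be the Jacobian of $Y$. Since $S$ is non-empty, restriction of line bundles gives an isomorphism
\[
(J(k)\otimes\Q)/C\ \cong\ \Pic(V)_\Q,
\]
where $C$ is spanned by the classes of the divisors of degree zero supported on $S$.

The algebra $E=\End(J)\otimes\Q$ is finite-dimensional and acts on $J(k)\otimes\Q$. Let $u\mapsto u^\dagger$ be the Rosati involution of the canonical polarization. It is positive, meaning that $\Tr(u^\dagger u)>0$ for all $u\neq0$ \cite[\S21, Theorem~1]{Mu}. Put
\[
e_i=\frac{1}{d_i}\,\pi_i^*\pi_{i*}\in E.
\]
We have $e_i^2=e_i$ because $\pi_{i*}\pi_i^*=d_i$. We have $e_i^\dagger=e_i$ because $\pi_i^*$ and $\pi_{i*}$ are dual under the canonical polarizations. As $V\to W_i$ is finite, $S$ is a union of fibres of $\pi_i$, and so $e_i$ preserves $C$. The induced operator on $\Pic(V)_\Q$ is again $d_i^{-1}\pi_i^*\pi_{i*}$, and it fixes $\lambda$.

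Consider $\Delta=(1-e_1)+(1-e_2)$. It preserves $C$ and kills $\lambda$. If $\Delta$ were invertible in $E$, its inverse would be a polynomial in $\Delta$, so it would preserve $C$ and invert $\Delta$ on $\Pic(V)_\Q$. This is impossible, since $\lambda\ne0$. Hence $\Delta u=0$ for some non-zero $u\in E$. Now
\[
0=\Tr(u^\dagger\Delta u)=\sum_{i=1}^2\Tr\Bigl(\bigl((1-e_i)u\bigr)^\dagger\,(1-e_i)u\Bigr),
\]
and positivity gives $e_iu=u$ for both $i$. Let $v\in\End(J)$ be a non-zero integer multiple of $u^\dagger$. Then $ve_i=v$, that is,
\[
d_iv=v\,\pi_i^*\pi_{i*}\qquad(i=1,2).
\]

Fix $y_0\in Y$, and let $a:Y\to J$ be given by $a(y)=[y-y_0]$. The morphism $\pi_{i*}\circ a$ sends $y$ to $[\pi_i(y)-\pi_i(y_0)]$, so it factors through $Z_i$. By the last display, $d_1d_2\,v\circ a$ therefore factors through both $Z_1$ and $Z_2$. This morphism is not constant, because $a(Y)$ generates $J$ and $d_1d_2v\ne0$. The function field of its image thus has transcendence degree one, and is contained in $k(W_1)\cap k(W_2)$.
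\end{proof}

\section{Realizing quotients of the universal cover as orbifolds.}\label{orb}

The common quotient given by Proposition~\ref{core} may be ramified, possibly wildly. To keep track of this we use the formal orbifolds of Kumar and Parameswaran \cite{KP}. The purpose of this section is to match these with quotients of universal covers.

An \emph{orbifold} $\cW$ consists of an affine curve $W$ together with, for each closed point $w$, a finite Galois extension $L_w$ of the completion $F_w$ of $F=k(W)$ at $w$. We require that $L_w=F_w$ for almost all $w$, and we consider $L_w$ only up to $F_w$-isomorphism. An affine curve is regarded as an orbifold in which every $L_w$ is trivial. An \emph{\'etale cover} $\cW'\to\cW$ is a cover $c:W'\to W$ such that $L_{w'}$ is isomorphic to $L_{c(w')}$ over $F_{c(w')}$, for every $w'$. We call $\cW$ \emph{minimal} if every \'etale cover with source $\cW$ has degree one.

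Let $\delta_w$ be the valuation in $L_w$ of the different of $L_w/F_w$. The \emph{canonical class} of $\cW$ is
\[
\kappa(\cW)=\kappa(W)+\sum_w\frac{\delta_w}{[L_w:F_w]}\,[w]\ \in\ \Pic(W)_\Q.
\]
For an \'etale cover $c:\cW'\to\cW$, the Hurwitz formula and the transitivity of the different give
\begin{equation}\label{hurwitz}
\kappa(\cW')=c^*\kappa(\cW).
\end{equation}

Now fix an affine curve $U$, with $K$, $\tK$ and $\tR$ as in the introduction. A \emph{quotient field} of $\tU$ is a subfield $F\subset\tK$, finitely generated over $k$, such that $\tK/F$ is Galois and $\Gal(\tK/F)$ preserves $\tR$. This notion depends only on the $k$-algebra $\tR$. Every finite extension of $K$ in $\tK$ is a quotient field.

\begin{la}\label{dictionary}
\begin{enumerate}
\item[(a)] Each quotient field $F$ is the function field of an orbifold $\cW_F$ with underlying curve $W_F=\Spec(F\cap\tR)$. This orbifold depends only on $F$ and $\tR$. An inclusion $F\subset F'$ of quotient fields induces an \'etale cover $\cW_{F'}\to\cW_F$. If $F\supset K$, then $\cW_F$ is the finite \'etale cover of $U$ with function field $F$.
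\item[(b)] Let $U\to\cW$ be an \'etale cover of an orbifold, and let $F\subset K$ be the function field of $\cW$. Then $F$ is a quotient field and $\cW=\cW_F$. Moreover, $\tU$ is determined up to isomorphism by $\cW$.
\end{enumerate}
\end{la}

\begin{proof}
(a) Let $\Sigma$ be the set of places of $\tK/k$ whose valuation rings do not contain $\tR$. These are the places over the points at infinity of $U$, and $\tR$ is the intersection of the valuation rings of all the other places. The set $\Sigma$ is stable under $\Gal(\tK/F)$, so it is the full inverse image of a set $\Sigma_F$ of places of $F$. This set is non-empty and finite, because $KF$ is a finite extension of both $K$ and $F$. Removing $\Sigma_F$ from the projective model of $F$ gives an affine curve $W_F$, whose ring of functions is $F\cap\tR$.

For $w\in W_F$, let $L_w$ be the compositum of $\tK$ and $F_w$ in a separable closure of $F_w$. It is Galois over $F_w$, and independent of the embedding of $\tK$. The extension $\tK/KF$ is unramified at the places over $w$, and the residue field is algebraically closed. So $L_w$ is the completion of $KF$ at any place over $w$. In particular it is finite over $F_w$, and trivial for almost all $w$. This defines $\cW_F$.

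If $F\subset F'$, then $\Sigma_{F'}$ is the inverse image of $\Sigma_F$, so $W_{F'}\to W_F$ is a cover. For $w'$ over $w$ we have $\tK F'_{w'}=\tK F_w$, so it is an \'etale cover of orbifolds. The last assertion is immediate from the construction.

(b) Consider the finite separable extensions of $F$ all of whose completions over each $w\in W$ embed in $L_w$ over $F_w$. Since the $L_w$ are Galois, this class is closed under conjugation and compositum. Every completion of $K$ over $w$ is isomorphic to $L_w$. Hence $K$ belongs to the class, and a finite separable extension of $K$ belongs to it if and only if it is unramified over $U$. So $\tK$ is the union of the fields in the class. It is therefore Galois over $F$, and $\tR$ is the integral closure of $\cO(W)$ in it. All the assertions follow.
\end{proof}

\begin{la}\label{intersect}
If $F_1$ and $F_2$ are quotient fields and $F=F_1\cap F_2$ is not $k$, then $F$ is a quotient field.
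\end{la}

\begin{proof}
The field $F$ is a function field in one variable, and each $F_i$ is finite over it. Suppose that $F_1/F$ is inseparable. Then every $f\in F$ has a $p$-th root in $F_1$, since otherwise $f$ would be a separating variable for $F_1$. This root also lies in $F_2$, because $\tK/F_2$ is separable. So $F$ is perfect, which is absurd. Thus $\tK/F$ is separable.

Let $F^s\supset\tK$ be a separable closure of $F$. The open subgroups $\Gal(F^s/F_i)$ generate an open subgroup of $\Gal(F^s/F)$ with fixed field $F$, so they generate the whole group. Each of them preserves $\tK$ and $\tR$. Hence so does $\Gal(F^s/F)$.
\end{proof}

We also need to know that every orbifold occurs as some $\cW_F$. This is a form of the known results on covers with prescribed local behavior (\cite{Ha80}, \cite{Ka}, \cite{Ha00}; see also \cite{KP}). We include the standard argument.

\begin{prop}\label{exists}
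Every orbifold $\cW$ has an \'etale cover $U\to\cW$ in which $U$ is an affine curve.
\end{prop}

\begin{proof}
Let $F=k(W)$. It suffices to find, for each $w$ with $L_w\ne F_w$, a finite Galois extension of $F$ that is unramified over $W^\circ=W-\{w\}$ and has completion $L_w$ at $w$. We may then take $U$ to be the normalization of $W$ in the compositum of these extensions.

Let $G_w$ be the absolute Galois group of $F_w$, with its map to $\pi_1(W^\circ)$, and let $\tau:G_w\to I=\Gal(L_w/F_w)$ be the projection. We have to extend $\tau$ to $\pi_1(W^\circ)$. Let $P\subset I$ be the wild inertia group, so that $I/P$ is cyclic of order $n$ prime to $p$. The group $\Pic(W)$ is divisible, being a quotient of the group of points of a Jacobian. So some $f\in F$ has divisor of the form $w-nD$ on $W$. The extension $F(f^{1/n})$ is unramified over $W^\circ$, and its completion at $w$ is the unique tame extension of degree $n$. Thus $\tau$ modulo $P$ extends.

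Choose a chain $P=P_0\supset\dots\supset P_s=1$ of normal subgroups of $I$ with elementary abelian quotients. Suppose that $\rho_i:\pi_1(W^\circ)\to I/P_i$ extends $\tau$ modulo $P_i$. Through $\rho_i$, the group $M=P_i/P_{i+1}$ becomes a locally constant sheaf on $W^\circ$. On an affine noetherian scheme of characteristic $p$, the \'etale cohomology of any $p$-torsion sheaf vanishes in degrees at least $2$ \cite[X, Th\'eor\`eme~5.1]{SGA4}. So $H^2(\pi_1(W^\circ),M)$, which injects into $H^2(W^\circ,M)$, is zero. Hence $\rho_i$ lifts to a homomorphism $\rho$ with values in $I/P_{i+1}$.

On $G_w$, the maps $\rho$ and $\tau$ modulo $P_{i+1}$ differ by a cocycle with values in $M$. Let $j:W^\circ\to W$ be the inclusion. The localization sequence for $j_!M$ contains
\[
H^1(W^\circ,M)\longrightarrow H^1(G_w,M)\longrightarrow H^2(W,j_!M)=0.
\]
Since coboundaries extend, the cocycle itself extends to $\pi_1(W^\circ)$. Twisting $\rho$ by this extension gives a homomorphism $\rho_{i+1}$ that extends $\tau$ modulo $P_{i+1}$. The result follows by induction.
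\end{proof}

\section{Main Theorem}\label{final}

We can now classify affine curves up to commensurability. When $\kappa(U)\neq0$, Sections~\ref{common} and~\ref{orb} show that any two quotient fields contain a third. A genus estimate shows that this descent must stop.

\begin{thm}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $U$ be an affine curve over $k$ of genus $g$ with $r$ points at infinity.
\begin{enumerate}
\item[(a)] The curve $U$ is commensurable with $\A^1$ if and only if $\kappa(U)=0$.
\item[(b)] Suppose that $\kappa(U)\ne0$. Then $U$ is an \'etale cover of a minimal orbifold $\cW(U)$, which is unique up to isomorphism. The degree of this cover is $[\Gamma_U:\Pi_U]$, and is at most $2g-2+r$. An affine curve is commensurable with $U$ if and only if it is an \'etale cover of $\cW(U)$.
\item[(c)] The assignment $U\mapsto\cW(U)$ is a bijection from the set of commensurability classes of affine curves, other than the class of $\A^1$, to the set of isomorphism classes of minimal orbifolds with non-zero canonical class.
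\end{enumerate}
\end{thm}

\begin{proof}
Part (a) follows from Proposition~\ref{torsion}, since $\kappa(\A^1)=0$ and the vanishing of $\kappa$ is a commensurability invariant.

For (b), we first bound the degree $n=[K:F]$ for any quotient field $F\subset K$. By Lemma~\ref{dictionary} and \eqref{hurwitz}, $\kappa(U)$ is the pullback of $\kappa(\cW_F)$. So $\Pic(W_F)_\Q\neq0$, and $W_F$ has positive genus. The ramification indices of $U\to W_F$ at the $r$ points at infinity add up to at least $n$. The Hurwitz formula therefore gives $2g-2\geq n-r$. Thus
\[
[K:F]\le 2g-2+r.
\]

Choose a quotient field $F\subset K$ for which $[K:F]$ is as large as possible. We claim that
\begin{equation}\label{gamma}
\Gamma_U=\Gal(\tK/F).
\end{equation}
The right side is contained in the left by definition. Let $\gamma\in\Gamma_U$; then $\gamma F$ is also a quotient field. Let $V$ be the finite \'etale cover of $U$ with function field $K\cdot\gamma F$. It is an \'etale cover of both $\cW_F$ and $\cW_{\gamma F}$. By \eqref{hurwitz}, the non-zero class $\kappa(V)$ is a pullback from both $W_F$ and $W_{\gamma F}$. So $F\cap\gamma F\neq k$ by Proposition~\ref{core}, and $F\cap\gamma F$ is a quotient field by Lemma~\ref{intersect}. The choice of $F$ now forces $F\subset\gamma F$. The same holds for $\gamma^{-1}$, and hence $\gamma F=F$.

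It follows that $\Gamma_U$ acts on $W_F=\Spec(F\cap\tR)$. An affine curve of positive genus has only finitely many automorphisms, so the image of $\Gamma_U$ in $\Aut(W_F)$ is a finite group $G$. The field $F^G$ is the fixed field of $\Gamma_U$ in $\tK$, and $\tK$ is algebraic over it, so $\tK/F^G$ is Galois. Its Galois group preserves $\tR$, which is the integral closure of $\cO(W_F)^G$. Thus $F^G$ is a quotient field, and $G=1$ by the choice of $F$. This proves \eqref{gamma}. In particular $[\Gamma_U:\Pi_U]=[K:F]$.

By \eqref{gamma}, every quotient field contains $F$. Put $\cW(U)=\cW_F$. If $U\to\cW$ is any \'etale cover of an orbifold, then Lemma~\ref{dictionary} shows that the function field of $\cW$ contains $F$, and that $\cW$ is an \'etale cover of $\cW(U)$. This shows both that $\cW(U)$ is minimal and that it is the only minimal orbifold of which $U$ is an \'etale cover.

If $U'$ is commensurable with $U$, we may identify their universal covers. Then $k(U')$ is a quotient field, so it contains $F$, and $U'$ is an \'etale cover of $\cW(U)$. Conversely, any two curves that are \'etale covers of $\cW(U)$ have isomorphic universal covers, by Lemma~\ref{dictionary}(b). This completes the proof of (b).

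By (a), (b) and \eqref{hurwitz}, the assignment in (c) is well defined and injective. Let $\cW$ be a minimal orbifold with $\kappa(\cW)\ne0$, and choose an \'etale cover $U\to\cW$ as in Proposition~\ref{exists}. Then $\kappa(U)\ne0$ by \eqref{hurwitz}, and $\cW(U)\cong\cW$ by uniqueness. So the assignment is surjective.
\end{proof}

The curves with torsion canonical bundle thus play the role that arithmetic curves play over $\mathbb C$:

\begin{cor}\label{equiv}
For an affine curve $U$ the following are equivalent.
\begin{enumerate}
\item[(i)] The bundle $\Omega_U$ has finite order in $\Pic(U)$.
\item[(ii)] The curves $U$ and $\A^1$ have isomorphic universal covers.
\item[(iii)] The group $\Gamma_U$ is transitive on $\tU(k)$.
\item[(iv)] The subgroup $\Pi_U$ has infinite index in $\Gamma_U$.
\item[(v)] There is a finite \'etale correspondence $U\leftarrow V\to U'$ without a core.
\end{enumerate}
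\end{cor}

\begin{proof}
Theorem~\ref{main} gives (i)$\Rightarrow$(ii) and (iv)$\Rightarrow$(i). The translations of $\A^1$ lift to its universal cover, and the deck transformations are transitive on each fibre; so (ii)$\Rightarrow$(iii). The orbits of $\Pi_U$ on $\tU(k)$ correspond to the infinitely many points of $U$; so (iii)$\Rightarrow$(iv). Proposition~\ref{core}, applied to $\kappa(V)$, gives (v)$\Rightarrow$(i).

Finally assume (i), and take $V$ and $x$ as in Proposition~\ref{torsion}. Both $K$ and $k(x)$ are quotient fields of $\tU$. If $F=K\cap k(x)$ were not $k$, it would be a quotient field by Lemma~\ref{intersect}. The ring of functions $F\cap\tR$ of the affine curve $W_F$ would then lie in $\cO(U)\cap k[x]=k$, which is impossible. So (v) holds.
\end{proof}

At the other extreme, the universal cover may determine the curve.

\begin{cor}\label{simple}
Let $U$ be an affine curve of genus $g\geq2$ with $\kappa(U)\neq0$, whose completion has a simple Jacobian. Then $\Gamma_U=\Pi_U$, and every curve commensurable with $U$ is a finite \'etale cover of $U$. Two curves satisfying these hypotheses are commensurable only if they are isomorphic.
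\end{cor}

\begin{proof}
The curve underlying $\cW(U)$ has positive genus, and its Jacobian is an isogeny factor of that of $U$. So it has genus $g$. By the Hurwitz formula, $U\to\cW(U)$ has degree one, and hence $\cW(U)=U$. Now apply Theorem~\ref{main}.
\end{proof}

\begin{cor}\label{count}
The number of commensurability classes of affine curves over $k$ is one if $k=\Fp$, and is the cardinality of $k$ otherwise.
\end{cor}

\begin{proof}
Over $\Fp$ we have $\Pic(U)_\Q=0$ for every affine curve, so there is one class. Suppose that $k\neq\Fp$. There is a simple abelian surface over $\Fp$ \cite{HZ}. It is isogenous to a principally polarized one, which by Weil's theorem is the Jacobian $J$ of a curve $X$ of genus two. The variety $J$ remains simple over $k$.

Let $x\in X(k)-X(\Fp)$, and put $U_x=X_k-\{x\}$. Under the isomorphism $\Pic(U_x)\cong J(k)$, the canonical bundle corresponds to $[K_X-2x]$, where $K_X$ is a canonical divisor. The morphism $x\mapsto[K_X-2x]$ is finite and is defined over $\Fp$, and all torsion points of $J(k)$ lie in $J(\Fp)$. So $\kappa(U_x)\neq0$. By Corollary~\ref{simple}, $U_x$ and $U_{x'}$ are commensurable only if $x$ and $x'$ lie in one orbit of the finite group $\Aut(X)$. This gives $|k|$ classes. There are no more, since there are only $|k|$ affine curves up to isomorphism.
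\end{proof}

The rigidity disappears if only one of the two maps is required to be \'etale, as in the relation studied by Bogomolov and Tschinkel \cite{BT}.

\begin{cor}\label{dominate}
For any two affine curves $U$ and $U'$, some finite \'etale cover of $U$ has a finite morphism to $U'$.
\end{cor}

\begin{proof}
Fix $n>1$ prime to $p$. The group $\Pic(U')$ is divisible, and each of its elements is the class of a reduced effective divisor. So there is such a divisor $D$ with $(1-1/n)[D]=-\kappa(U')$. Attach to each point of $D$ the tame extension of degree $n$. The resulting orbifold has canonical class zero. By Propositions~\ref{exists} and~\ref{torsion}, there is thus a cover $V'\to U'$ such that $V'$ is finite \'etale over $\A^1$. Choose a finite morphism $U\to\A^1$. Any connected component of $U\times_{\A^1}V'$ is finite \'etale over $U$ and finite over $U'$.
\end{proof}

Only half of this picture persists in characteristic zero. Proposition~\ref{core} and the proof of Theorem~\ref{main}(b) remain valid there, so a canonical bundle of infinite order still forces the existence of a core. But a trivial canonical bundle no longer rules one out. For example, the complement in $\A^1_{\mathbb C}$ of $0$, $1$ and a transcendental number is not arithmetic, and so all of its \'etale correspondences have cores \cite{Mo}. It is the supply of wild covers in Lemma~\ref{approx} that makes the canonical class the exact dividing line in characteristic $p$.

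\begin{thebibliography}{SGA4}

\bibitem[Ab]{Ab} S.~Abhyankar, \emph{Coverings of algebraic curves}, Amer. J. Math. \textbf{79} (1957), 825--856.

\bibitem[BT]{BT} F.~Bogomolov and Yu.~Tschinkel, \emph{Unramified correspondences}, in: Algebraic number theory and algebraic geometry, Contemp. Math. \textbf{300}, Amer. Math. Soc., 2002, 17--25.

\bibitem[Bu]{Bu} F.~Buonerba, \emph{Belyi maps with bounded ramification and universal curves}, preprint, 2026, arXiv:2612.27302.

\bibitem[Ha80]{Ha80} D.~Harbater, \emph{Moduli of $p$-covers of curves}, Comm. Algebra \textbf{8} (1980), 1095--1122.

\bibitem[Ha00]{Ha00} D.~Harbater, \emph{Embedding problems with local conditions}, Israel J. Math. \textbf{118} (2000), 317--355.

\bibitem[HS]{HS} D.~Harbater and K.~Stevenson, \emph{Embedding problems and open subgroups}, Proc. Amer. Math. Soc. \textbf{139} (2011), 1141--1154. Numbering as in the preprint of December 2009.

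\bibitem[HZ]{HZ} E.~Howe and H.~J.~Zhu, \emph{On the existence of absolutely simple abelian varieties of a given dimension over an arbitrary field}, J. Number Theory \textbf{92} (2002), 139--163.

\bibitem[Ka]{Ka} N.~Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier \textbf{36} (1986), no.~4, 69--106.

\bibitem[Ke]{Ke} K.~Kedlaya, \emph{\'Etale covers of affine spaces in positive characteristic}, C. R. Math. Acad. Sci. Paris \textbf{335} (2002), 921--926.

\bibitem[Kr]{Kr} R.~Krishnamoorthy, \emph{Correspondences without a core}, Algebra Number Theory \textbf{12} (2018), 1173--1214.

\bibitem[KP]{KP} M.~Kumar and A.~J.~Parameswaran, \emph{Formal orbifolds and orbifold bundles in positive characteristic}, Internat. J. Math. \textbf{30} (2019), 1950067.

\bibitem[Ma]{Ma} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

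\bibitem[Mo]{Mo} S.~Mochizuki, \emph{Correspondences on hyperbolic curves}, J. Pure Appl. Algebra \textbf{131} (1998), 227--244.

\bibitem[Mu]{Mu} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck and J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, tome~3, Lecture Notes in Math. \textbf{305}, Springer, 1973.

\bibitem[Ta03]{Ta03} A.~Tamagawa, \emph{Unramified Skolem problems and unramified arithmetic Bertini theorems in positive characteristic}, Doc. Math., Extra Volume Kato (2003), 789--831.

\bibitem[Ta06]{Ta06} A.~Tamagawa, \emph{Correspondences on curves in positive characteristic}, in: Primes and knots, Contemp. Math. \textbf{416}, Amer. Math. Soc., 2006.

\end{thebibliography}

\end{document}
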